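\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{tikz}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{conj}{Semigroup Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\calt}{\mathcal T}
\newcommand{\calv}{\mathcal V}
\newcommand{\calk}{\mathcal K}
\newcommand{\calO}{\mathcal O}
\newcommand{\calf}{\mathcal F}
\newcommand{\calr}{\mathcal R}
\newcommand{\calx}{\mathcal X}
\newcommand{\tX}{\widetilde X}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\pc}{pc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

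\title[Complete intersections and the semigroup condition]
{Complete intersections with homology sphere links which violate the semigroup condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\keywords{normal surface singularities, complete intersections, integral homology spheres,
splice diagrams, semigroup condition, Casson invariant, surgery formula, periodic constant}
\subjclass[2020]{Primary 32S25, 32S50; Secondary 14B05, 14M10, 57K31}

\begin{abstract}
Neumann and Wahl conjectured that if the link of a complete intersection surface singularity is an
integral homology sphere, then its splice diagram satisfies the semigroup condition. We disprove this
by an infinite family of explicit complete intersections in $\C^4$. They have no irreducible
hypersurface section, yet they satisfy the Casson Invariant Conjecture: their Hilbert series differs
from the reduced topological Poincar\'e series, but has the same periodic constant. We also prove that
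this periodic constant bounds the geometric genus of every singularity whose link is the
$(-1)$--surgery along a connected sum of algebraic knots, and that the two--node diagram proposed by
Neumann and Wahl as a test case carries no complete intersection.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Every connected negative definite plumbing graph is the resolution graph of a normal surface
singularity. It is much harder to decide which graphs belong to complete intersections. For
integral homology sphere links Neumann and Wahl proposed a complete answer. Such a link is encoded
by its splice diagram \cite{EN}. If the weights of the diagram satisfy the \emph{semigroup condition}
(see \ref{ss:graphs}), then one can write down complete intersection equations, said to be of
\emph{splice type}, which realize the link \cite{NW2}. The converse is Conjecture~1 of \cite{NW3}.

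\begin{conj}
If the link of an isolated complete intersection surface singularity is an integral homology sphere,
then its splice diagram satisfies the semigroup condition.
\end{conj}

The conclusion holds whenever the knots associated with the ends of the graph are cut out by
functions, in particular for the suspensions $z^n+g(x,y)=0$ \cite{NW3}. It fails for Gorenstein
singularities, by Luengo-Velasco, Melle-Hern\'andez and N\'emethi \cite{LMN}. Stevens \cite{St} found
equations of such Gorenstein singularities, which are not complete intersections. Wahl returned to
the problem in \cite{W1,W2}. In \cite[\S3]{W2} he asks whether every complete intersection with
integral homology sphere link is of splice type, and whether one particular diagram with two nodes,
which violates the condition, carries a complete intersection.

Our results on the geometric genus use the surgery formulae of L\'aszl\'o, Nagy and N\'emethi \cite{LNN}, whose
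one--vertex case is due to Braun and N\'emethi \cite{BN}. One reduces the topological Poincar\'e series
of the graph to the variable of a vertex $v$. The branches at $v$ enter the reduced series $Z_v(t)$ only
through their monodromy zeta functions, and the normalized Seiberg--Witten invariant is recovered
from the \emph{periodic constant} of $Z_v(t)$. For a singularity of splice type and a node $v$, the series
$Z_v(t)$ is the Hilbert series of the graded ring associated with $v$. This is how N\'emethi and Okuma
\cite{NO} proved the Casson Invariant Conjecture of \cite{NW1} for these singularities.

The surgery formula, however, only sees the periodic constant. This leaves room for graded rings with
the expected periodic constant on graphs where $Z_v(t)$ has negative coefficients, and so is not a
Hilbert series at all. We construct such rings, and show that they deform to complete intersections.

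Our main result (Theorem \ref{th:main}) is that for every odd $c\geq 9$ the integral homology sphere
\[
S^3_{-1}(T_{2,3}\,\#\,T_{2,3}\,\#\,T_{2,c})
\]
is the link of an explicit complete intersection in $\C^4$. Hence the Semigroup Conjecture is false.
The examples satisfy the Casson Invariant Conjecture. Thus, even for complete intersections, the
Casson invariant formula does not force the equations to be of splice type, a possibility raised in
the introduction of \cite{NW3}. We do not address the Semigroup Conjecture for hypersurfaces.

We prove two further results. The periodic constant bounds the geometric genus of \emph{every}
analytic structure on $S^3_{-1}(\calk)$, for any connected sum $\calk$ of algebraic knots
(Theorem \ref{th:bound}). Also, the two--node diagram in Wahl's question carries no complete
intersection (Theorem \ref{th:test}).

Several ingredients of the construction are classical. Deforming the section ring of a line bundle of
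degree one on a rational cuspidal curve is the method of Stevens \cite{St}, the work closest to ours.
He realizes the above manifold for $c=3$ by a Gorenstein singularity in $\C^6$ with nine equations.
Our ring defines a double cover of Arnold's open swallowtail \cite{Ar}. Our two equations perturb a
double structure on this surface, of the kind studied by Ferrand \cite{Fe} and Valla \cite{Va}. For
curves, a drop of the embedding dimension like the one we use occurs in the examples of Herzog--Kunz
\cite{HK} and Griffin \cite{Gr}.

\subsection{}
Section \ref{s:prel} recalls the semigroup condition and the surgery formula, and evaluates the
formula for $S^3_{-1}(\calk)$. The results are stated in Section \ref{s:main}. We construct the graded ring
in Section \ref{s:ring} and deform it in Section \ref{s:proof}. These two sections suffice to disprove
the conjecture. In Section \ref{s:pg} we use the surgery formula to compute the geometric genus of the
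examples and to prove the upper bound. Section \ref{s:test} treats the two--node diagram.

\section{Preliminaries}\label{s:prel}

\subsection{Resolution graphs. The semigroup condition.}\label{ss:graphs}
Let $(X,o)$ be a normal surface singularity whose link $M$ is an integral homology sphere. Let $\calt$ be
the graph of its minimal good resolution, with vertices $\calv$ and exceptional curves $E_u$. It is a
unimodular tree of rational curves, and it is determined by the oriented manifold $M$ \cite{Ne}. We write
$\kappa_u$ for the valency of $u$, $K$ for the canonical cycle, and $E_u^*$ for the cycles with
$E_u^*\cdot E_u=-1$ and $E_u^*\cdot E_{u'}=0$ for $u'\neq u$.

Vertices of valency one are \emph{ends}, and those of valency at least three are \emph{nodes}. The splice
diagram is obtained by suppressing the vertices of valency two. At a node $v$, in the direction of a
component $\calt_i$ of $\calt\setminus v$, it carries the weight $|\det \calt_i|$. For an end $u$ of $\calt$
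lying in $\calt_i$, let $\ell'_{vu}$ be the product of those weights which sit at nodes strictly between
$v$ and $u$ and point away from the path joining them. The \emph{semigroup condition} \cite[\S1]{NW3}
requires that, for every node $v$ and every $i$, the weight $|\det\calt_i|$ belongs to the semigroup
generated by these numbers $\ell'_{vu}$.

\subsection{Periodic constants. The surgery formula.}
Let $S(t)=\sum_{n\geq0}c_nt^n$. If for some $p>0$ the sum $\sum_{n<pN}c_n$ is a polynomial in $N$ for large
$N$, then its constant term is the \emph{periodic constant} $\pc(S)$. In this paper $c_n$ will always agree
with a polynomial $\chi(n)$ for large $n$. In that case
\begin{equation}\label{eq:pc}
\pc(S)=\sum_{n\geq 0}\,(c_n-\chi(n)).
\end{equation}

Fix $v\in\calv$ and write $E_v^*=\sum_um_uE_u$. The topological Poincar\'e series reduced to $v$ is
\[
Z_v(t)=\prod_{u\in\calv}(1-t^{m_u})^{\kappa_u-2}.
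\]
Let $\fs(\calt)=-\mathfrak{sw}_{\sigma_{can}}(M)-(K^2+|\calv|)/8$ be the normalized Seiberg--Witten
invariant, with the sign convention of \cite{LNN}. For integral homology spheres
$\mathfrak{sw}_{\sigma_{can}}(M)$ is the Casson invariant $\lambda(M)$ \cite{Lim}. We need the
following case of the surgery formulae.

\begin{thm}[\cite{BN,LNN}]\label{th:surgery}
If $\calt_i$ are the components of $\calt\setminus v$, then
$\fs(\calt)=\pc(Z_v)+\sum_i\fs(\calt_i)$.
\end{thm}

If $(X,o)$ is a complete intersection with geometric genus $p_g$, then by \cite{La,Du} its Milnor number
and the signature of its Milnor fibre are
\begin{equation}\label{eq:LD}
\mu=12p_g+K^2+|\calv|,\qquad \sigma=-8p_g-K^2-|\calv|.
\end{equation}
So the identity $\sigma=8\lambda(M)$ of the Casson Invariant Conjecture is equivalent to
$p_g=\fs(\calt)$.

\subsection{Surgeries along algebraic knots.}\label{ss:knots}
Consider $\nu\geq1$ singular plane branches, with knots $\calk_i$ and Alexander polynomials $\Delta_i$. Let
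$G_i$ be the set of gaps of the value semigroup of the $i$-th branch, and put $\delta_i=|G_i|$. Then
$\Delta_i(t)=1+(t-1)\sum_{\gamma\in G_i}t^\gamma$. Set
\[
\calk=\calk_1\#\cdots\#\calk_\nu,\qquad \Delta=\prod_i\Delta_i,\qquad \delta=\sum_i\delta_i,\qquad
N_i=\sum_{\gamma\in G_i}\gamma-\binom{\delta_i}{2}.
\]

Let $C$ be a rational curve on a smooth surface, with $C^2=-1$, whose singularities are $\nu$ cusps of
these topological types. The boundary of its neighbourhood is the integral homology sphere
$S^3_{-1}(\calk)$, cf.\ \cite[8.1]{BN}. The graph $\calt$ is obtained by resolving the cusps. It has a
vertex $v$ corresponding to $C$, and the components $\calt_i$ of $\calt\setminus v$ are the minimal embedded
resolution graphs of the cusps. Conversely, contracting the $\calt_i$, we see that every normal
singularity $(X,o)$ with this link has a resolution $\tX$ whose exceptional set is such a curve $C$.

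\begin{proposition}\label{prop:top}
One has $Z_v(t)=\Delta(t)/(1-t)^2$ and $\ \fs(\calt)=\pc(Z_v)=\binom{\delta}{2}+\sum_iN_i$.
\end{proposition}

\begin{proof}
The cycle $E_v^*$ is the total transform of $C$. By A'Campo's formula \cite{AC}, the vertices of
$\calt_i$ contribute $\Delta_i(t)/(1-t)$ to $Z_v(t)$. The vertex $v$ contributes $(1-t)^{\nu-2}$. This gives the
first formula.

Each $\calt_i$ blows down to a smooth point, so $\fs(\calt_i)=0$, and $\fs(\calt)=\pc(Z_v)$ by Theorem
\ref{th:surgery}. Since $\Delta(1)=1$ and $\Delta'(1)=\delta$, the difference
$Z_v(t)-\sum_{n\geq0}(n+1-\delta)t^n$ is a polynomial whose value at $1$ is
\[
\tfrac12\Delta''(1)=\sum_i\sum_{\gamma\in G_i}\gamma+\sum_{i<j}\delta_i\delta_j
=\binom\delta2+\sum_iN_i .
\]
Now apply \eqref{eq:pc}.
\end{proof}

On the analytic side, let $L=\calO_C(-C)$. It has degree one, so $\chi(L^n)=n+1-\delta$. We have the exact
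sequences $0\to\calO_{\tX}(-(n+1)C)\to\calO_{\tX}(-nC)\to L^n\to0$, and $H^1(\calO_{\tX}(-nC))=0$ for
$n\gg0$. Therefore
\begin{equation}\label{eq:pg}
p_g(X,o)\leq\sum_{n\geq0}h^1(C,L^n),
\end{equation}
with equality if all the maps $H^0(\calO_{\tX}(-nC))\to H^0(C,L^n)$, $n\geq 0$, are onto.

\section{The main result: the new complete intersections}\label{s:main}

\subsection{}
Fix an odd integer $c\geq9$. Separate the even and the odd powers of a variable $r$ in
\begin{equation}\label{eq:PQ}
(cz-r)^c=P-rQ,\qquad P,Q\in\Z[z,r^2].
\end{equation}
For $r=0$ we have $P=c^cz^c=zQ$. Hence
\[
\alpha=(zQ-P)/r^2\qquad\text{and}\qquad \beta=-Q-4z\alpha
\]
belong to $\Z[z,r^2]$. We regard them as polynomials in $y$ and $z$ by substituting $r^2=y+z^2$. Put
\[
e=y-3z^2,\qquad q=x^2+6yz-2z^3+xz^2 .
\]
Let $X_c\subset\C^4$, with coordinates $x,y,z,w$, be defined by
\begin{equation}\label{eq:X}
yq-w^2=\alpha,\qquad ye^2-2xwe+x^2q=\beta .
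\end{equation}

\begin{thm}\label{th:main}
Let $c\geq9$ be odd.

(a) The germ $(X_c,o)$ is an isolated complete intersection surface singularity. Its link is the
integral homology sphere $M_c=S^3_{-1}(T_{2,3}\,\#\,T_{2,3}\,\#\,T_{2,c})$.

(b) The zero set of every non--zero function in the maximal ideal of $\calO_{X_c,o}$ is reducible.

(c) The Casson Invariant Conjecture holds for $(X_c,o)$. More precisely,
\[
p_g=\frac{(c+1)^2}{4}+2,\qquad \mu=2c^2+2c+24,\qquad \sigma=-c^2-15=8\lambda(M_c).
\]
\end{thm}

\begin{corollary}
The Semigroup Conjecture is false. The manifold $M_c$ is the link of a complete intersection, but it is
not the link of any singularity of splice type.
\end{corollary}

\begin{proof}
The vertex $v$ of \ref{ss:knots} is a node. The three graphs $\calt_i$ blow down to smooth points, so all
the weights at $v$ equal $1$. The splice diagram is the following.
\begin{center}
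\begin{tikzpicture}[scale=0.95,every node/.style={font=\scriptsize}]
\draw (-2.2,0)--(2.2,0) (0,0)--(0,-1.5);
\draw (-3.3,0.6)--(-2.2,0)--(-3.3,-0.6) (3.3,0.6)--(2.2,0)--(3.3,-0.6);
\draw (-1,-2.2)--(0,-1.5)--(1,-2.2);
\foreach \a/\b in {0/0,-2.2/0,2.2/0,0/-1.5,-3.3/0.6,-3.3/-0.6,3.3/0.6,3.3/-0.6,-1/-2.2,1/-2.2}
 \fill (\a,\b) circle (2pt);
\node at (0,0.28) {$v$};
\node at (-0.5,0.18) {$1$}; \node at (0.5,0.18) {$1$}; \node at (0.17,-0.4) {$1$};
\node at (-1.8,0.18) {$7$}; \node at (1.8,0.18) {$7$}; \node at (0.55,-1.15) {$2c+1$};
\node at (-2.5,0.38) {$2$}; \node at (-2.5,-0.38) {$3$};
\node at (2.5,0.38) {$2$}; \node at (2.5,-0.38) {$3$};
\node at (-0.48,-1.6) {$2$}; \node at (0.48,-1.62) {$c$};
\end{tikzpicture}
\end{center}
The semigroup condition at $v$ requires $1\in\langle2,3\rangle$ and $1\in\langle 2,c\rangle$. It fails in all
three directions. Singularities of splice type exist only for diagrams which satisfy the condition.
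\end{proof}

\subsection{}
N\'emethi and Nicolaescu \cite{NN} conjectured that $p_g\leq\fs(\calt)$ for all normal singularities with
rational homology sphere link. This is true for almost rational graphs \cite{N}, which covers the
case $\nu=1$ below, and for $S^3_{-1}(T_{2,3}\#T_{2,3})$ \cite{NO2}. It is false for
$S^3_{-5}(T_{3,4}\#T_{2,7})$ \cite{LMN}. For the surgery coefficient $-1$ it always holds.

\begin{thm}\label{th:bound}
Let $\calk$ be a connected sum of algebraic knots. Every normal surface singularity with link
$M=S^3_{-1}(\calk)$ satisfies
\[
p_g\leq-\lambda(M)-\frac{K^2+|\calv|}{8}.
\]
In particular, $(X_c,o)$ has the largest geometric genus among the singularities with link $M_c$.
\end{thm}

\subsection{}
The test case of \cite[\S1]{NW3} and \cite[\S3]{W2} is the splice diagram with two nodes and weights
$(2,3,1;\,2,3,37)$. Its resolution graph has two adjacent nodes, decorated by $-7$ and $-1$. Each of them
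is adjacent to two ends, decorated by $-2$ and $-3$. For this diagram the prediction of Neumann and Wahl
is correct.

\begin{thm}\label{th:test}
No complete intersection singularity has this resolution graph.
\end{thm}

\section{A graded ring with three cuspidal edges}\label{s:ring}

\subsection{The ring $R$.}
Let $\C[s,\eta]$ have its usual grading. We define its elements
\[
z=\frac{s^2+\eta^2}{c+1},\qquad l=s^2+z,\qquad r=s^2-z,\qquad k=s^2-2z,\qquad m=s^2-3z,
\]
and
\begin{equation}\label{eq:param}
x=sm,\qquad y=s^2k,\qquad w=slk,\qquad U=s\eta^c,\qquad V=l\eta^c .
\end{equation}
The degrees of $z,x,y,w,U,V$ are $2,3,4,5,c+1,c+2$. Set
\[
B=\C[z,x,y,w]\subset\C[s,z],\qquad R=B[U,V]\subset\C[s,\eta].
\]
The surface $\Spec B$ is the open swallowtail. With $e=y-3z^2$ and $q_0=x^2+6yz-2z^3$, direct expansion gives
\begin{equation}\label{eq:ident}
e=lm,\qquad q_0=l^2k,\qquad r^2=y+z^2,\qquad \eta^2=cz-r .
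\end{equation}
Since $k=r-z$ and $4zk+m^2=r^2$, the definitions of $\alpha$ and $\beta$ give
\begin{equation}\label{eq:branch}
k\beta-m^2\alpha=-(r-z)Q-r^2\alpha=P-rQ=\eta^{2c}.
\end{equation}
Multiplying by $s^2$, $sl$ and $l^2$ we obtain
\begin{equation}\label{eq:squares}
U^2=y\beta-x^2\alpha,\qquad UV=w\beta-xe\alpha,\qquad V^2=q_0\beta-e^2\alpha .
\end{equation}

\begin{lemma}\label{lem:cusps}
The map $\C^2\to\Spec R$ is finite and bijective. It is an isomorphism away from the three lines
$r\eta=0$. At the points of these lines other than the origin, the analytic local ring of $\Spec R$ is
as follows.

(a) On the two lines $r=0$ it is $\C\{z-z_0,r^2,r^3\}$, where $(z,r)$ are local coordinates on $\C^2$.

(b) On the line $\eta=0$ it is $\C\{s-s_0,\eta^2,\eta^c\}$.

Here $z_0$ and $s_0$ are the values of $z$ and $s$ at the point. In particular, $C=\Proj R$ is a rational
curve with exactly three singular points, which are plane cusps of types $(2,3)$, $(2,3)$ and $(2,c)$.
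\end{lemma}

\begin{proof}
The map is finite because $z$ and $x$ vanish simultaneously only at the origin. We claim that
\begin{equation}\label{eq:B}
B=\{f\in\C[s,z]\ :\ r\text{ divides }\partial f/\partial s\}.
\end{equation}
The derivatives of $x,y,w$ are $3r$, $4sr$ and $(5s^2+2z)r$, which gives one inclusion. As polynomials in
$s$, the elements $x,y,w$ are monic of degrees $3,4,5$. So every $f\in\C[s,z]$ is the sum of an element of $B$
and of some $as+bs^2$ with $a,b\in\C[z]$. Since $r$ divides $a+2bs$ only if $a=b=0$, the claim follows.

In particular $r^2\C[s,z]\subset B$, so the map from the $(s,z)$--plane to $\Spec B$ is an isomorphism
over $r^2\neq0$. On $r=0$ it is injective, since there $(z,x)=(s^2,-2s^3)$. Thus the values of the
generators of $R$ determine $s$, $z$ and $\eta^2$. Away from the origin $s$ and $l$ have no common zero, so $U$ and
$V$ determine $\eta^c$ as well. As $c$ is odd, the map $\C^2\to\Spec R$ is injective, hence bijective.

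It follows that the local rings of $\Spec R$ are the analytic subalgebras generated by $R$ in the local
rings of $\C^2$. Where $\eta\neq0$ the functions $(s,z)$ are local coordinates. This settles the points with
$r\eta\neq0$.

The locus $r=0$ is the pair of lines $\eta^2=cs^2$. At a non--zero point of it $s\eta\neq0$, and $(z,r)$ are local
coordinates. By \eqref{eq:B} the elements of $B$ have no term linear in $r$, and $z,r^2,r^3\in B$. So $B$ generates
$\C\{z-z_0,r^2,r^3\}$. The function $U$ does not vanish at the point, and $U^2,UV\in B$ by \eqref{eq:squares}.
Hence $U$ and $V$ belong to this algebra, which proves (a).

At a non--zero point of $\eta=0$ we have $sr\neq0$. So $B$ generates $\C\{s-s_0,\eta^2\}$, and adjoining $U$ and
$V$ amounts to adjoining $\eta^c$. This proves (b). The germs of $C$ at its singular points are the slices
$z=z_0$ and $s=s_0$, which are transversal to the $\C^*$--orbits.
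\end{proof}

\subsection{The equations of $R$.}
Introduce a variable $\tau$ of degree $-1$, and put
\[
\varepsilon=\tau^{c-7},\qquad q_\tau=q_0+\tau xz^2 .
\]
The degrees of $\alpha$ and $\beta$ are $2c-4$ and $2c-2$. Therefore the following nine equations in the
variables $z,x,y,w,U,V,\tau$ are homogeneous:
\begin{equation}\label{eq:nine}
\begin{aligned}
xw-ye&=\varepsilon U, &\quad xq_\tau-we&=\varepsilon V, &\quad yq_\tau-w^2&=\varepsilon^2\alpha,\\
xV-eU&=\varepsilon\beta, & yV-wU&=\varepsilon x\alpha, & wV-q_\tau U&=\varepsilon e\alpha,\\
U^2&=y\beta-x^2\alpha, & UV&=w\beta-xe\alpha, & V^2&=q_\tau\beta-e^2\alpha .
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:free}
The equations \eqref{eq:nine} with $\tau=0$ generate all the relations among the six generators of $R$.
Moreover, $R$ is a free $\C[z,x]$--module with basis $1,\,y,\,w,\,U,\,V,\,yV$.
\end{lemma}

\begin{proof}
Let $R'$ be the graded ring defined by these equations. The first six say that the matrix
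\[
\begin{pmatrix} x&y&w&U\\ e&w&q_0&V\end{pmatrix}
\]
has rank at most one. They hold in $R$, since by \eqref{eq:param} and \eqref{eq:ident} every column is a
multiple of $(s,l)^T$. The last three are \eqref{eq:squares}. So there is a surjection $R'\to R$.

In $R'/(z,x)$ we have $e=y$, $q_0=0$ and $\beta\in(y)$, and the equations give
\[
y^2=yw=w^2=yU=wV=U^2=UV=V^2=0,\qquad wU=yV .
\]
Hence the six listed elements span $R'/(z,x)$, and so they generate $R'$ over $\C[z,x]$. By Lemma
\ref{lem:cusps} the fraction field of $R$ is $\C(s,\eta)$, which has degree $2\cdot3=6$ over $\C(z,x)$.
Therefore the composition of the surjections $\C[z,x]^6\to R'\to R$ is injective, and both maps are
isomorphisms.
\end{proof}

\section{The proof of Theorem \ref{th:main}(a)--(b)}\label{s:proof}

\subsection{The degeneration to $\Spec R$.}
Let $F$ and $G$ be the left hand sides of \eqref{eq:X}. On $\C^4$ we define
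\[
U=xw-ye,\qquad V=xq-we .
\]
The following identities hold even if $x,y,w,e,q$ are regarded as independent variables:
\begin{equation}\label{eq:syz}
\begin{aligned}
xV-eU&=G, &\quad yV-wU&=xF, &\quad wV-qU&=eF,\\
U^2&=yG-x^2F, & UV&=wG-xeF, & V^2&=qG-e^2F .
\end{aligned}
\end{equation}
On $X_c$ we have $F=\alpha$ and $G=\beta$. So the functions $z,x,y,w,U,V$ embed $X_c$ in $\C^6$, and they satisfy
\eqref{eq:nine} with $\tau=1$. We give them the weights $2,3,4,5,c+1,c+2$.

Let $A=\C[x,y,z,w]/(F-\alpha,G-\beta)$. Let $\calr\subset A[\tau,\tau^{-1}]$ be the subring generated by $\tau$ and
by the six elements $\tau^{-2}z,\ \tau^{-3}x,\ \dots,\ \tau^{-c-2}V$. When working in $\calr$ we denote these six elements
simply by $z,x,\dots,V$. By homogeneity they satisfy \eqref{eq:nine}. Put $\calx=\Spec\calr$.

\begin{lemma}\label{lem:gr}
$\calr/\tau\calr=R$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:free}, $\calr/\tau\calr$ is a quotient of the two--dimensional domain $R$. It is enough to show
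that its dimension is at least two. Every component of $X_c$ has dimension at least two. Since $\tau$ is not a
zero divisor and $\calr[\tau^{-1}]=A[\tau,\tau^{-1}]$, every component of $\calx$ has dimension at least three.
Evaluation at $o\in X_c$ maps $\calr$ onto $\C[\tau]$, so $\tau$ is not a unit. The principal ideal theorem
ends the proof.
\end{proof}

\subsection{Smoothness.}
Let $\calx^\circ\subset\calx$ be the open set where $z,x,y,w,U,V$ do not all vanish.

\begin{proposition}\label{prop:smooth}
At every point $p$ with $\tau(p)=0$, the space $\calx^\circ$ is smooth of dimension three.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:gr}, $\Spec R$ is the Cartier divisor $\tau=0$. So $\calx$ has dimension three at $p$, and it is
smooth there if $\Spec R$ is. At the remaining points $\Spec R$ has embedding dimension three, by Lemma
\ref{lem:cusps}. Hence it suffices to prove that $d\tau=0$ in the cotangent space $\fm_p/\fm_p^2$ of $\calx$.
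Since $c\geq9$, we have $\varepsilon\in\fm_p^2$.

\smallskip
\noindent\emph{The lines $r=0$.} Using the $\C^*$--action we may assume that $s=1$. Then at $p$
\[
(z,x,y,w)=(1,-2,-1,-2),\qquad e=q_\tau=-4,
\]
and $de=dy-6\,dz$, $\ dq_\tau=-4\,dx+6\,dy-12\,dz-2\,d\tau$. The first and the third equations of \eqref{eq:nine}
give
\begin{align*}
0=d(xw-ye)&=-2\,dx+5\,dy-6\,dz-2\,dw,\\
0=d(yq_\tau-w^2)&=4\,dx-10\,dy+12\,dz+4\,dw+2\,d\tau .
\end{align*}
Adding twice the first line to the second we get $d\tau=0$.

\smallskip
\noindent\emph{The line $\eta=0$.} Here $U=V=0$, $z\neq0$, $r=cz$ and $x=(c-2)sz\neq0$. By \eqref{eq:PQ}, at $p$ we have
$P-rQ=0$ and $P+rQ=(2cz)^c$. Thus $Q\neq0$ and $\alpha=(1-c)zQ/r^2\neq0$.

Consider the following two polynomials in the three variables $x,y,z$:
\[
\Phi=y\beta-x^2\alpha,\qquad \Psi=x^2q_0-ye^2 .
\]
The map $(s,z)\mapsto(x,y,z)$ given by \eqref{eq:param} is an immersion at the point in question, since
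$\partial x/\partial s=3r\neq0$. By \eqref{eq:ident} and \eqref{eq:branch} it pulls back $\Phi$ to $s^2(cz-r)^c$ and $\Psi$
to $0$. So the differentials of $\Phi$ and $\Psi$ annihilate the same plane of $\C^3$. Since
$\partial\Phi/\partial x=-2x\alpha\neq0$, the differential of $\Psi$ is a multiple of that of $\Phi$.

On $\calx$ we have $\Phi=U^2\in\fm_p^2$. Hence $d\Phi=0$, and therefore $d\Psi=0$, in $\fm_p/\fm_p^2$. Finally, by the
first two equations of \eqref{eq:nine},
\[
\Psi+\tau x^3z^2=x(xq_\tau-we)+e(xw-ye)=\varepsilon(xV+eU)\in\fm_p^2 .
\]
As $x^3z^2\neq0$ at $p$, we get $d\tau=0$.
\end{proof}

\subsection{The link.}\label{ss:link}
The quotient $\tX=\calx^\circ/\C^*$ is the strict transform of $X_c$ under the weighted blow--up of $\C^6$. The map
$\tX\to X_c$ is proper, and it is an isomorphism over $X_c\setminus o$.

The action of $\C^*$ on $\calx^\circ$ is free. Where $\tau\neq0$ this is clear. On $\tau=0$ it follows from the
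equivariant bijection of Lemma \ref{lem:cusps}. So $\calx^\circ\to\tX$ is a principal $\C^*$--bundle. The equation
$\tau=0$ descends to the reduced exceptional curve $C=\Proj R$, and $\tX$ is a smooth surface near $C$ by
Proposition \ref{prop:smooth}. Hence $(X_c,o)$ is two--dimensional and has at most an isolated singularity. It is
given by two equations in $\C^4$, so it is a complete intersection, and it is normal.

Since $\tau$ has degree $-1$, the local sections of $L^n=\calO_C(-nC)$ are the homogeneous local functions of degree
$n$ on $\Spec R\setminus o$. In particular $L$ pulls back to $\calO(1)$ on the normalization $\Proj\C[s,\eta]$ of $C$.
Thus $C^2=-1$. By Lemma \ref{lem:cusps} and \ref{ss:knots} the link is $M_c$. This proves part (a). \qed

\smallskip
By Lemma \ref{lem:free} the ring $R$ has depth two, so the functions on $\Spec R\setminus o$ extend over $o$. That is,
\begin{equation}\label{eq:sections}
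H^0(C,L^n)=R_n .
\end{equation}
An element of $R_n$ is a polynomial of weight $n$ in $z,x,y,w,U,V$. The same polynomial, read as a function on $X_c$,
lifts it to $H^0(\calO_{\tX}(-nC))$. Hence equality holds in \eqref{eq:pg}.

\subsection{Hypersurface sections.}
Assume that a non--zero function on $(X_c,o)$ has irreducible zero set, and let $n>0$ be its order along $C$. The strict
transform of the zero set meets $C$ in one point. So the induced section of $L^n$ has a single zero, and by
\eqref{eq:sections} we get $(as+b\eta)^n\in R$ for some $(a,b)\neq(0,0)$.

The vector field $\eta\,\partial_s-s\,\partial_\eta$ annihilates $z$. By Lemma \ref{lem:cusps}(a) it maps every element of
$R$ to a polynomial vanishing on the lines $\eta^2=cs^2$. Hence
\[
(as+b\eta)(a\eta-bs)=ab\,(\eta^2-s^2)+(a^2-b^2)\,s\eta
\]
is a multiple of $\eta^2-cs^2$. Since $c\neq1$, this forces $ab=a^2-b^2=0$, a contradiction. This proves
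part (b). \qed

\begin{remark}
The ring $R$ has six generators and nine relations. The first two equations of \eqref{eq:nine} eliminate $U$ and $V$
as soon as $\tau\neq0$, and then \eqref{eq:syz} reduces the other seven to \eqref{eq:X}. The terms
$\varepsilon U$ and $\varepsilon V$ have positive order in $\tau$ exactly when $c>7$. Thus it is the large cusp $T_{2,c}$ which
makes a complete intersection possible.
\end{remark}

\section{Periodic constants and the geometric genus}\label{s:pg}

\subsection{The proof of Theorem \ref{th:main}(c).}
By Lemma \ref{lem:free} the Hilbert series of $R$ is
\[
H(t)=\frac{1+t^4+t^5+t^{c+1}(1+t+t^5)}{(1-t^2)(1-t^3)}
=\frac{1-t+t^3+t^{c+1}(1-t^2+t^3)}{(1-t)(1-t^2)} .
\]
By \eqref{eq:sections} and Riemann--Roch, $h^1(L^n)=\dim R_n-(n+1-\delta)$. Since equality holds in \eqref{eq:pg},
we obtain $p_g=\pc(H)$ from \eqref{eq:pc}.

On the topological side, Proposition \ref{prop:top} gives
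\[
Z_v(t)=\frac{(1-t+t^2)^2(1+t^c)}{(1-t)(1-t^2)}=1-t+\cdots .
\]
The difference of the two numerators is $(t-t^c)(1-t)^3$. Hence
\[
H(t)-Z_v(t)=\frac{(1-t)(t-t^c)}{1+t}.
\]
As $c$ is odd, this is a polynomial, and it vanishes at $t=1$. So the two series have the same periodic constant.
By Proposition \ref{prop:top},
\[
p_g=\pc(H)=\pc(Z_v)=\fs(\calt).
\]
Here $\delta=(c+3)/2$, and the numbers $N_i$ are $1$, $1$ and $(c^2-1)/8$. This gives $p_g=(c+1)^2/4+2$. The number
$K^2+|\calv|$ does not change under blowing up. On $\tX$ the canonical cycle is $-(2\delta-1)C$, so
$K^2+|\calv|=1-(c+2)^2$. The values of $\mu$ and $\sigma$ now follow from \eqref{eq:LD}. \qed

\subsection{The proof of Theorem \ref{th:bound}.}
We use the notation of \ref{ss:knots}. For a smooth point $b\in C$ and $n\in\Z$ set
\[
L_n=L^n\otimes\calO_C((\delta-1-n)\,b).
\]
These line bundles have degree $\delta-1$, so $h^0(L_n)=h^1(L_n)$. They lie on a line in the generalized Jacobian
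of $C$, and we count the intersections of this line with the theta divisor. (Polynomial theta functions of
rational cuspidal curves are familiar from the rational solutions of the KP hierarchy, see \cite{Wi}.)

\begin{lemma}\label{lem:theta}
For general $b$ one has $\sum_{n\in\Z}h^0(L_n)\leq\sum_iN_i$.
\end{lemma}

\begin{proof}
Choose a coordinate $\xi$ on the normalization $\PP^1$ such that the cusps lie at finite points $a_i$. Let
$\calO_i\subset\C\{\xi-a_i\}$ be their local rings. Since $L$ pulls back to $\calO(1)$, there are germs
$g_i\in\C\{\xi-a_i\}$ such that the sections of $L^n$ are the polynomials $f$ of degree at most $n$ with
$f\exp(ng_i)\in\calO_i$ for all $i$.

Let $W$ be the $\delta$--dimensional space of the functions $f=(\xi-b)^{1-\delta}f_0$, where $f_0$ is a polynomial of
degree at most $\delta-1$. Let $h_i$ be the germ $g_i+\log(\xi-b)$ minus its value at $a_i$. Writing a section of
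$L_n$ as $(\xi-b)^nf$, we get
\[
H^0(L_n)=\{f\in W\ :\ f\exp(nh_i)\in\calO_i\text{ for all }i\}.
\]
We choose $b$ such that $\rho_i:=h_i'(a_i)=g_i'(a_i)+1/(a_i-b)$ is non--zero for all $i$.

Let $f_{ij}$ be the $j$-th Taylor coefficient of $f$ at $a_i$. By Hermite interpolation, the $f_{ij}$ with
$0\leq j<\delta_i$ form a basis of the dual space $W^*$. The subspace $\calO_i\subset\C\{\xi-a_i\}$ is defined by $\delta_i$
linear equations, one for each gap $\gamma\in G_i$, which expresses the coefficient of order $\gamma$ through
coefficients of lower order. Therefore $H^0(L_n)$ is the common kernel of $\delta$ linear forms
\[
\sum_{j\leq\gamma}\phi_{i\gamma j}(n)\,f_{ij}\qquad(1\leq i\leq \nu,\ \gamma\in G_i),
\]
where $\phi_{i\gamma j}$ is a polynomial in $n$ with leading term $(\rho_in)^{\gamma-j}/(\gamma-j)!$.

Let $D(n)$ be the determinant of these forms. Expand their exterior product. A non--zero term chooses, for each $i$,
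pairwise distinct indices $j_\gamma\geq0$, $\gamma\in G_i$. Its degree in $n$ is
$\sum_i\sum_{\gamma\in G_i}(\gamma-j_\gamma)\leq\sum_iN_i$. Equality holds exactly when
$\{j_\gamma\}=\{0,\dots,\delta_i-1\}$ for every $i$. So the coefficient of $n^{\sum_iN_i}$ in $D(n)$ is
\[
\pm\prod_i\rho_i^{N_i}\,\det\Big(\frac1{(\gamma-j)!}\Big)_{\gamma\in G_i,\ 0\leq j<\delta_i},
\]
where the entries with $j>\gamma$ are zero. Now $\gamma!/(\gamma-j)!$ is a monic polynomial of degree $j$ in $\gamma$. So each
of these determinants is a non--zero multiple of a Vandermonde determinant. Hence $D$ has degree exactly
$\sum_iN_i$.

The determinant of a matrix of polynomials vanishes at any point to an order at least equal to the corank of the matrix
there. At an integer $n$ this corank is $h^0(L_n)$, and the lemma follows.
\end{proof}

For $0\leq n\leq\delta-1$ we have $L^n\subset L_n$, hence
\[
h^1(L^n)=\delta-1-n+h^0(L^n)\leq\delta-1-n+h^0(L_n).
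\]
For $n\geq\delta$ we have $L_n\subset L^n$, hence $h^1(L^n)\leq h^1(L_n)=h^0(L_n)$. By \eqref{eq:pg}, Lemma
\ref{lem:theta} and Proposition \ref{prop:top},
\[
p_g\leq\binom\delta2+\sum_iN_i=\fs(\calt).
\]
The last assertion of the theorem follows from Theorem \ref{th:main}(c). \qed

\section{The case of the two--node diagram}\label{s:test}

\subsection{}
We prove Theorem \ref{th:test}. Assume that $(X,o)$ is a Gorenstein singularity with the given graph. We show that its
embedding dimension is at least $6$ and that its multiplicity is at most $14$. This suffices, since a complete
intersection of embedding codimension at least $4$ has multiplicity at least $2^4=16$.

Blow down the $(-1)$--node and then its two ends. We get a resolution $\tX$ with exceptional set $C\cup E_2\cup E_3$.
Here $C$ is a rational curve with one ordinary cusp and $C^2=-1$. The curves $E_j$ are smooth and rational, $E_j^2=-j$, and
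they meet $C$ transversally at distinct smooth points $p_j$. Put
\[
D_n=nC+\lceil n/2\rceil E_2+\lceil n/3\rceil E_3,\qquad \calf_n=\calO_C(-D_n).
\]
The exceptional part of the divisor of a function has non--positive intersection with $E_2$ and $E_3$. So a function of order
$n$ along $C$ is a section of $\calO_{\tX}(-D_n)$, and it induces a non--zero section of $\calf_n$. The degrees are as follows.
\[
\begin{array}{c|cccccccccccc}
n&1&2&3&4&5&6&7&8&9&10&11&12\\ \hline
\deg\calf_n&-1&0&0&0&0&1&0&1&1&1&1&2
\end{array}
\]

By adjunction the canonical cycle is $K=-D_7-C$. As $(X,o)$ is Gorenstein, $K$ is a canonical divisor, so
$\calf_7=\omega_C=\calO_C$. In other words $\calO_C(-7C)=\calO_C(4p_2+3p_3)$. For $n=2,3,4,5$ this gives
$\calf_n^{\otimes7}=\calO_C(j(p_2-p_3))$ with $j=1,-2,2,-1$ respectively. The group $\operatorname{Pic}^0(C)\simeq\C$ has no
torsion and $p_2\neq p_3$, so these $\calf_n$ are non--trivial. Therefore no function has order $1,\dots,5$ along $C$.

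\subsection{}
For $n\geq7$ the rational cycle $Y=-(n-7)(C+\frac12E_2+\frac13E_3)$ is nef, and $-D_n-C=K+\lceil Y\rceil$. The local
Kawamata--Viehweg theorem, see \cite{Sa}, states that $H^1(\calO_{\tX}(K+\lceil Y\rceil))=0$ for nef $Y$. Hence every
section of $\calf_n$, $n\geq7$, is induced by a function. In particular the orders $7,\dots,12$ all occur.

Let $n_0\in\{6,7\}$ be the smallest order of an element of the maximal ideal $\fm$. There are functions of the six orders
$n_0,\dots,n_0+5$. These orders are less than $2n_0$, so the functions are linearly independent modulo $\fm^2$. Thus the
embedding dimension is at least $6$.

Let $g_7$ be a function of order $7$. As a section of $\calO_{\tX}(-D_7)$ it has no zero on $C$. Since $\calf_{12}$ has degree
two, it has a section which vanishes at neither $p_2$ nor $p_3$. Lift it to a function $g_{12}$. As $D_{12}\cdot E_j=0$,
the corresponding section of $\calO_{\tX}(-D_{12})$ has no zero on $E_2\cup E_3$. So the strict transforms of $g_7=0$ and
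$g_{12}=0$ are disjoint, and
\[
\operatorname{mult}(X,o)\leq\dim\calO_{X,o}/(g_7,g_{12})=-D_7\cdot D_{12}=14 .
\]
This ends the proof of Theorem \ref{th:test}. \qed

\end{document}
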